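\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}
\def\rad{\operatorname{rad}}
\def\ad{\operatorname{ad}}
\def\db{\bar\partial}
\def\II{\mathrm{II}}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\cF{{\mathcal F}}
\def\cI{{\mathcal I}}
\def\cL{{\mathcal L}}
\def\cN{{\mathcal N}}
\def\cP{{\mathcal P}}
\begin{document}
\title[The Calabi-Yau problem in Riemannian manifolds]{The Calabi-Yau problem for
surfaces of prescribed mean curvature in Riemannian manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Calabi asked in 1965 whether a complete minimal surface in Euclidean space can be
bounded, and in 1996 Nadirashvili \cite{N} found a complete minimal disc in a ball of
$\R^3$. Much of the later work asks which conformal types occur and how common such
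surfaces are. In $\R^n$ the answer is due to Alarc\'on, Drinovec Drnov\v sek,
Forstneri\v c and L\'opez \cite{A-D-F-L}. Every conformal minimal immersion of a compact
bordered Riemann surface is a uniform limit of continuous maps which embed the boundary
and are complete conformal minimal immersions of the interior. Forstneri\v c \cite{F}
calls this kind of approximation the Calabi-Yau property, and raises the question of
whether it holds in general Riemannian manifolds. We prove that it holds in every
Riemannian manifold of dimension at least three. In an oriented 3-manifold the mean
curvature may also be any constant, or any given smooth function of position.

The cases previously known rest on formulas which represent the surface by a holomorphic
curve. Besides flat space, they include surfaces of mean curvature one in hyperbolic
3-space \cite{M-U-Y}, \cite{A-F}, and superminimal surfaces in the 4-sphere \cite{A-F-L}
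and in self-dual Einstein 4-manifolds \cite{F}. As far as we know, even the existence of a
complete bounded minimal surface in hyperbolic 3-space was open. We also obtain complete
proper minimal immersions of the interior of every bordered Riemann surface into any
manifold with a strictly convex exhaustion function. For Euclidean convex domains this is
in \cite{A-D-F-L}. In hyperbolic 3-space Mart\'\i n and White \cite{M-W} realize every
topological type, by embeddings, but do not prescribe the conformal type.

Our substitute for a representation formula resembles a construction of Gon\c calves and Uhlenbeck
\cite{G-U}. If one fixes the Hopf differential of a surface in a space-form and solves the
Gauss equation, the linearized operator is the Jacobi operator. The surfaces we need are
very unstable, and this operator is hard to control on them. Gon\c calves and Uhlenbeck
fix the second fundamental form only up to a complex gauge transformation, and find that
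transformation from the Gauss and Codazzi equations together. Their functional and its
positive Hessian are not available in a general manifold, but a similar choice of data and
unknowns is. With this choice, the large second fundamental form of the surface under
construction does not appear in the linearized equations at all.

The other ingredients have familiar sources. Gaining length $\delta$ at the cost of
$\delta^2$ in squared distance is Nadirashvili's idea. Spinning a small disc rapidly along
the boundary, by adding a high power of the coordinate to a spinor, is the Riemann-Hilbert
method of \cite{A-F} and \cite{A-D-F-L}. Our passage to the limit follows those papers.
Coupet, Sukhov and Tumanov \cite{C-S-T} used high winding in a similar way for
pseudoholomorphic discs. The new step is to correct the spinning surface to an exact
solution, with an error bound independent of the surface being deformed.

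\section{The gauge formulation}

Let $N$ be a smooth Riemannian manifold of dimension $n\ge3$, which need not be complete
or orientable. A dot denotes the complex bilinear extension of the metric. Let $T$ be a
smooth 3-form, and define the vector $T(v,v')$ by $T(v,v')\cdot v''=T(v,v',v'')$. A
\emph{$T$-surface} is a conformal immersion $f$ of a Riemann surface into $N$ whose mean
curvature vector $\vec H$ equals $T(e_1,e_2)$, for $e_1,e_2$ an oriented orthonormal
tangent frame. Thus $T=0$ gives minimal surfaces, and $H$ times the volume form of a
3-manifold gives mean curvature $H$.

We use the same letter for a form of type $(1,0)$ or $(0,1)$ and for its coefficient in a
local coordinate $z$. The conditions on a $T$-surface can be separated as follows.

1. There is a $(1,0)$ form $\Phi$ with values in $f^*TN\otimes\C$ such that
$\Phi\ne0$ everywhere and $\Phi\cdot\Phi=0$.

2. It satisfies $\nabla_{\bar z}\Phi=iT(\bar\Phi,\Phi)$. The right side is real.

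3. It is the derivative of $f$, that is, $df=2\Re(\Phi\,dz)$.

Take a $T$-surface $f$ as base point. Put $E=f^*TN$, $E_\C=E\otimes\C$ and $\Phi_0=f_z$.
The operator
$$\db=\nabla_{\bar z}-iT(\bar\Phi_0,\cdot\,)$$
makes $E_\C$ a holomorphic orthogonal bundle, and $\Phi_0$ spans a holomorphic null line
$L$. For constant mean curvature in a 3-dimensional space-form, the extension
$0\to L\to L^\perp\to L^\perp/L\to0$ is represented by a multiple of the form $\beta$ of
\cite{G-U}. The conformal factor and vector field sought there amount to a complex gauge
transformation of $E_\C$, modulo real ones. In the same spirit, we will prescribe a new
null form $\Psi$ and look for a surface with $\Phi=e^S\Psi$, where $S$ is a section of
$\mathfrak{so}(E_\C)$. Condition 1 then holds automatically, and a bound on $S$ determines
the induced metric up to a bounded factor.

For a small section $\xi$ of $E$ let $f_\xi=\exp_f\xi$. Identify $f_\xi^*TN$ with $E$ by
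parallel transport along the geodesics $\exp_f t\xi$. Then $T$ becomes a form $T_\xi$, and
the Levi-Civita connection becomes $\nabla+A_\xi$. The Jacobi equation gives
$$df_\xi=P(\xi)\nabla\xi+Q(\xi)df,\qquad A_\xi=B(\xi)\nabla\xi+B'(\xi)df .$$
Here $P,Q,B,B'$ are smooth near the zero section of $TN$ and do not depend on $f$. We have
$P,Q=I+O(|\xi|^2)$, while $B,B'=O(|\xi|)$ take vectors to skew endomorphisms. Given
$\Phi$, substitute $\omega=2\Re(\Phi\,dz)$ for $df_\xi$ and define
\begin{gather*}
W=P(\xi)^{-1}\big(\omega-Q(\xi)df\big),\qquad \hat A=B(\xi)W+B'(\xi)df,\\
\Theta(\xi,\Phi)=\hat A_{\bar z}-iT_\xi(\bar\Phi,\cdot\,)+iT(\bar\Phi_0,\cdot\,).
\end{gather*}
These expressions contain no derivatives of $\xi$ or $\Phi$, and they vanish at
$(\xi,\Phi)=(0,\Phi_0)$. Finally put $D(S)=(e^{\ad S}-1)/\ad S$, which is invertible for
small $S$.

\begin{prop}\label{prop:gauge}
Let $\Psi$ be a nowhere zero null $(1,0)$ form with $\db\Psi=\gamma\Psi$, where $\gamma$
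is a $(0,1)$ form with values in $\mathfrak{so}(E_\C)$. Put $\Phi=e^S\Psi$. If a small
smooth pair $(\xi,S)$ solves
\begin{equation}\label{eq:system}
\nabla\xi=W,\qquad \db S=-D(S)^{-1}\big(e^S\gamma e^{-S}+\Theta(\xi,\Phi)\big),
\end{equation}
then $f_\xi$ is a $T$-surface with $(f_\xi)_z=\Phi$.
\end{prop}

\begin{proof}
Since $(\db e^S)e^{-S}=D(S)\db S$, the second equation gives $\db\Phi+\Theta\Phi=0$. This
reads
\begin{equation}\label{eq:phi}
(\nabla+\hat A)_{\bar z}\Phi=iT_\xi(\bar\Phi,\Phi).
\end{equation}
The first equation gives $df_\xi=\omega$ and $\hat A=A_\xi$. So conditions 1--3 hold.
\end{proof}

A suitable $\gamma$ always exists. If $\varphi\cdot\Psi=0$, the skew map
\begin{equation}\label{eq:skew}
v\mapsto|\Psi|^{-2}\big((\bar\Psi\cdot v)\varphi-(\varphi\cdot v)\bar\Psi\big)
\end{equation}
takes $\Psi$ to $\varphi$, and we can apply this to $\varphi=\db\Psi$.

From now on $X$ is a compact connected Riemann surface with nonempty smooth boundary,
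lying in its double. Around each boundary circle choose a holomorphic coordinate $z=x+iy$,
with $x\in\R/2\pi\mathbb Z$ and $|y|\le2c$, in which $X$ is $y\ge0$. Extend $y$ smoothly so
that $y>2c$ on the rest of $X$, and put $X_t=\{y\ge t\}$. We call $\{y\le c\}$ the collar.
Norms of forms refer to a fixed conformal metric equal to $|dz|^2$ for $|y|\le 2c$. A
$T$-surface on $X$ is understood to be smooth up to the boundary. It is \emph{extendable}
if it is the restriction of a $T$-surface on some $X_t$ with $t<0$.

We also need the ordinary deformation theory of a fixed $T$-surface $f$ on $X$. Let
$\cF_1(\xi)$ be the vector $\vec H-T(e_1,e_2)$ of $f_\xi$, projected to the normal bundle
of $f$. Let $\cF_2(\xi)=(f_\xi)_z\cdot(f_\xi)_z\,dz^2$. The small zeros of
$\cF=(\cF_1,\cF_2)$ are the $T$-surfaces near $f$.

\begin{prop}\label{prop:onto}
The derivative $\cF'$ at $0$ maps $C^{2,\alpha}$ onto $C^\alpha\times C^{1,\alpha}$, and
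$W^{2,3}$ onto $L^3\times W^{1,3}$. One may in addition prescribe $\xi$ at two distinct
points $p,q$.
\end{prop}

\begin{proof}
Write $\xi=\nu+Vf_z+\bar Vf_{\bar z}$ with $\nu$ normal. The equation $\cF_1=0$ is
invariant under reparameterization, so
$$\cF_1'(\xi)=J\nu,\qquad
\cF_2'(\xi)=2\nabla_z\xi\cdot f_z=2\big(|f_z|^2\bar V_z-\nu\cdot\II_{zz}\big).$$
Here $\II$ is the second fundamental form, and $2J$ is the Laplacian of the normal bundle
plus terms of lower order.

By the theory of the Dirichlet problem, the map $\nu\mapsto(J\nu,\nu(p),\nu(q))$ on
$W^{2,3}$ has closed range of finite codimension. Suppose $(\mu,c_p,c_q)$ annihilates the
range, with $\mu\in L^{3/2}$. Extend $J$ to a neighborhood of $X$, and extend $\mu$ by
zero. Then $J^*\mu=-c_p\delta_p-c_q\delta_q$. A solution of a second order elliptic system
with Laplace principal part which vanishes on an open set vanishes on any connected domain
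containing that set \cite{Ar}. Hence $\mu=0$ away from $p,q$, and so $c_p=c_q=0$. The map
is therefore onto. For H\"older data, solve on a slightly larger surface and use interior
regularity.

Once $\nu$ is chosen, the second equation is a $\db$ equation for the vector field $V$.
It is solvable because $X$ lies in an open Riemann surface. Adding a holomorphic vector
field adjusts $V(p)$ and $V(q)$.
\end{proof}

\begin{cor}\label{cor:perturb}
Every nonempty open subset of $N$ contains a $T$-surface with domain $X$. Every
$T$-surface on $X$ is a $C^1$ limit of extendable ones which are injective on
$\partial X$, and injective on $X$ if $n\ge5$.
\end{cor}

\begin{proof}
By the implicit function theorem, a $T$-surface persists under small changes of the
metric, of $T$, and of the complex structure of $X$. There is a holomorphic immersion
$X\to\C\subset\R^n$ \cite{G-N}. Magnifying normal coordinates at a point of $N$ makes the
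metric tend to the flat one and $T$ tend to zero. This proves the first statement.

Next pull back the complex structure of $X_{-t}$ by diffeomorphisms $X\to X_{-t}$ tending
to the identity. Persistence gives extendable approximations, so we may assume that $f$ is
a $T$-surface on some $X_{-t}$. All maps $C^1$ close to $f$ separate distinct points in a
fixed neighborhood of the diagonal of $X\times X$. The remaining pairs $(p,q)$ form a
compact set. By Proposition \ref{prop:onto}, $f$ lies in a finite dimensional family of
$T$-surfaces on $X_{-t}$ for which evaluation at each such pair is a submersion to
$N\times N$. The diagonal of $N\times N$ has codimension $n$. Sard's theorem finishes the
proof, since $\partial X\times\partial X$ has dimension 2 and $X\times X$ has dimension 4.
\end{proof}

\section{Complete solutions}

Our main result is the following.

\begin{thm}\label{thm:main}
Let $\dim N\ge3$ and let $f:X\to N$ be a $T$-surface. Then $f$ is a uniform limit of
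continuous maps $F:X\to N$ which are injective on $\partial X$ and whose restrictions to
the interior of $X$ are complete $T$-surfaces. If $\dim N\ge5$, the maps $F$ can be taken
injective on $X$.
\end{thm}

By Corollary \ref{cor:perturb}, every ball in $N$ therefore contains a complete
$T$-surface bounded by Jordan curves and conformal to the interior of $X$. In dimensions 3
and 4 we make no claim that the surface is embedded.

\begin{thm}\label{thm:proper}
Let $\dim N\ge3$, and suppose that $N$ has a smooth function $\psi$ with positive definite
Hessian and compact sublevel sets. Then every conformal minimal immersion $X\to N$ is a
limit, uniformly on compact subsets of the interior, of complete proper conformal minimal
immersions of the interior of $X$.
\end{thm}

This applies to hyperbolic space, to every Cartan-Hadamard manifold, and to small geodesic
balls in any manifold. Both theorems come from repeating one deformation. Fix
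$p_0\in X_{2c}$, and let $\rad f$ be the distance from $p_0$ to $\partial X$ in the metric
induced by $f$.

\begin{thm}\label{thm:step}
For each compact $K\subset N$ there are $\delta_0,C>0$ with the following property. Let
$0<\delta\le\delta_0$. Put $\epsilon=\delta^3$ if $T=0$, and $\epsilon=\delta^2$
otherwise. Suppose given an extendable $T$-surface $f$ with $f(X)\subset K$, a continuous
section $\eta$ of $E$ with $|\eta|\le1$, a smooth function $b:\partial X\to(0,1]$, and a
set $U$ consisting of one open arc in each boundary circle. Then there are extendable
$T$-surfaces $\exp_f\xi_m$, tending to $f$ in $C^1$ on compact subsets of the interior,
such that for all large $m$:
\begin{enumerate}
\item[(i)] $\big|\,|\xi_m|-\delta\,b(x)e^{-2my}/\sqrt2\,\big|\le C\epsilon$ on $X$, where
the second term is read as zero outside the collar;
\item[(ii)] $|\eta\cdot\xi_m|\le C\epsilon$ on $X$ outside $U\times[0,c]$;
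\item[(iii)] if $b\equiv1$, then $\rad(\exp_f\xi_m)\ge\rad f+\delta/C$.
\end{enumerate}
\end{thm}

It is essential that $\delta_0$ and $C$ do not depend on $f$. Only the size of $m$ does.

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Corollary \ref{cor:perturb} we may assume that $f$ is extendable. We first show that
$\rad f$ can be made larger than any given $R$, by a change which is arbitrarily small in
$C^0(X)$, and in $C^1$ on a given compact subset of the interior.

Take $r>0$ small and let $K$ be the closed $r$-neighborhood of $f(X)$. For $o\in f(X)$,
$d(p,o)\le r$ and small $\xi\in T_pN$, Taylor's formula gives
$$d(\exp_p\xi,o)^2\le d(p,o)^2-2\,\xi\cdot\exp_p^{-1}o+C'|\xi|^2 .$$
Let $\ell=\lceil CR/\delta\rceil$, and choose disjoint sets of arcs $U_1,\dots,U_\ell$.
Starting from $f_0=f$, obtain $f_j$ by applying Theorem \ref{thm:step} to $f_{j-1}$ with
$b\equiv1$, $U=U_j$ and $\eta=\exp_{f_{j-1}}^{-1}f$. At a given point of $X$, each step
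increases $d(f_j,f)^2$ by at most $O(\delta^2)$, except for at most one step, which
increases it by at most $O(\delta)$. Thus
$$d(f_j,f)^2\le C''(\ell\delta^2+\delta)=O(\delta)$$
as long as the earlier surfaces lie in $K$. For small $\delta$ this is less than $r^2$, so
by induction they all do. By (iii), $\rad f_\ell>R$. Taking $m$ large at each step gives
the $C^1$ approximation.

Now alternate this construction with Corollary \ref{cor:perturb}. We obtain extendable
$T$-surfaces $F_j$ and numbers $t_j\downarrow0$ such that the $F_j$-distance from $p_0$ to
$\partial X_{t_j}$ exceeds $j$. Moreover $F_j$ is injective on $Z$, where $Z=X$ if $n\ge5$
and $Z=\partial X$ otherwise. Make the changes so small that $F_j$ converges, uniformly on
$X$ and in $C^1$ on compact subsets of the interior, to a map $F$ as close to $f$ as
required, and that for every $j$
$$|dF|\ge\tfrac12|dF_j|\ \text{ on }X_{t_j},\qquad
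d(F(p),F(q))\ge\tfrac12d(F_j(p),F_j(q))$$
for all $p,q\in Z$ at distance at least $1/j$. Then $F$ is injective on $Z$, and is a
complete conformal immersion of the interior. It is a $C^1$ weak solution of
$\nabla_{\bar z}F_z=iT(F_{\bar z},F_z)$, and so is a smooth $T$-surface there.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:proper}]
Let $f$ be extendable, and let $M>\max\psi\circ f$. We show that $\psi\circ f$ can be
raised above $M$ on $\partial X$, while it is lowered arbitrarily little on $X$, and $f$
changes arbitrarily little in $C^1$ on a given compact subset of the interior.

Take $K=\{\psi\le M+4\}$. Apply Theorem \ref{thm:step} $\ell=O(\delta^{-2})$ times, with
disjoint sets of arcs, and with $\eta$ a fixed small multiple of $\nabla\psi$. At each
step take $b=1$ where the current boundary value of $\psi$ is at most $M+1$, and
$b=\delta$ where it is at least $M+2$. The increment of $\psi$ is $\nabla\psi\cdot\xi_m$
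plus a term comparable to $|\xi_m|^2$. At any point of $X$, the terms
$|\nabla\psi\cdot\xi_m|$ add up to $O(\ell\delta^3+\delta)=O(\delta)$. By (i), for large
$m$ the quadratic term lies between $0$ and $O(\delta^2)$, and is $O(\delta^4)$ where
$\psi\ge M+3$. At boundary points where $\psi\le M+1$ it is at least $\kappa\delta^2$,
with $\kappa>0$ depending only on $K$ and $\psi$.

For small $\delta$ the surfaces therefore stay in $K$, and no value of $\psi$ ever falls
by more than $O(\delta)$. With $\ell=\lceil(M+2-\min\psi)/\kappa\delta^2\rceil$, each
boundary value passes $M+1$ at some step, and so ends above $M$.

Alternate this with the construction in the previous proof. We can then require in
addition that $\psi\circ F_j>j$ on $\{0\le y\le t_j\}$, and that all later changes together
lower $\psi\circ F_j$ by less than $1$. The limit on the interior is complete and proper.
\end{proof}

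This leaves Theorem \ref{thm:step} to be proved.

\section{Solutions with a boundary layer}

Fix $K$ and an extendable $T$-surface $f$ with $f(X)\subset K$, defined on a neighborhood
of $X'=X_{-t_0}$. Constants $C$ depend only on $X$, $N$, $T$ and $K$. Constants $C_f$ may
depend on all the data except the large integer $m$, and $o(1)$ refers to $m\to\infty$. We
work on $Y=X_{-1/(2m)}\subset X'$, with the weights and norm
$$\rho=y+1/m,\qquad w=(m\rho)^{-1/4},\qquad \|v\|=\sup_Y\rho|v|/w .$$
Note that $m^{-1/4}/C\le w\le C$, and that $\|w\|_{L^3(Y)}\le Cm^{-1/4}$.

The linearization of \eqref{eq:system} at $\xi=0$, $S=0$, for $\Psi=\Phi_0$ and
$\gamma=0$, is
$$\cL(\xi,S)=\big(\nabla\xi-2\Re(S\Phi_0\,dz),\ \db S+\Theta'(\xi,S\Phi_0)\big),$$
where $\Theta'$ is the derivative of $\Theta$ at $(0,\Phi_0)$. The system is
overdetermined, so at first we solve only part of it. For a continuous pair $u=(\xi,S)$ and
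$v=(v_1,v_2)$, we write $\cL u\doteq v$ when the following hold.
\begin{enumerate}
\item[(a)] $S\in W^{1,3}$, and the second equation of $\cL u=v$ holds.
\item[(b)] In the collar, the first equation holds on the vector $\partial_y$, as an
ordinary differential equation along each line of constant $x$.
\item[(c)] On $X_c$ we have $\xi\in W^{1,3}$, and the first equation holds after adding
$*\nabla k$ to its left side, for some section $k\in W^{1,3}_0(X_c,E)$.
\end{enumerate}
Let $\cI v_1$ be the section which vanishes on $X_c$ and satisfies
$\nabla_y(\cI v_1)=v_1(\partial_y)$ in the collar. Integration gives
$|\cI v_1|\le4w\|v_1\|$.

\begin{thm}\label{thm:linear}
There is a linear map $v\mapsto u(v)=(\xi,S)$ on continuous data over $Y$ such that
$\cL u(v)\doteq v$ and
\begin{gather*}
\sup_Y|\xi-\cI v_1|+\|\xi\|_{W^{1,3}(X_c)}\le C_f\,m^{-1/4}\|v\|,\\
|S|\le Cw\|v_2\|+C_f\,m^{-1/4}\|v\| .
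\end{gather*}
\end{thm}

We prove this last. It implies the two bounds
\begin{equation}\label{eq:bounds}
\sup|u(v)|\le(C+o(1))\|v\|,\qquad |u(v)|\le C_f\,w\|v\| .
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:step}]
\emph{The prescribed form.} We first choose smooth sections $a,\theta$ of $E_\C$ over the
collar such that
\begin{equation}\label{eq:null}
\theta\cdot\theta=a\cdot\theta=a\cdot\Phi_0=0,\qquad a\cdot a=-2\,\Phi_0\cdot\theta\ne0,
\end{equation}
and such that $|\theta|=b(x)$, and $|\eta\cdot\theta|\le\delta^2$ on
$\partial X\setminus U$.

The set $\partial X\setminus U$ is a union of intervals. On it, approximate $\eta$ within
$\delta^2$ by a smooth $\eta'$ whose component tangent to the surface never vanishes. Let
$t$ be the unit vector along that component, $e$ a unit tangent field orthogonal to $t$,
and $\nu$ a unit normal field. Let $e'$ be the unit vector along
$(\eta'\cdot t)\nu-(\eta'\cdot\nu)t$. Then $\theta=e+ie'$ is null and orthogonal to
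$\eta'$. Also $\Phi_0\cdot\theta$ is a nonzero multiple of $1\pm t\cdot e'$, which is not
zero. Over an interval we can then choose $a$.

The solutions of \eqref{eq:null} at a point form a connected set. Indeed, the possible
$\theta$ form a copy of $\C^*\times\C^{n-2}$. For $n\ge4$ the possible $a$ form a connected
quadric. For $n=3$ there are two, and they are exchanged when the phase of $\theta$ makes
a full turn. So $(a,\theta)$ extends across $U$, and then over the collar. Replacing it by
$(sa,s^2\theta)$, for a positive function $s$, gives $|\theta|=b(x)$.

Let $0\le\chi(y)\le1$ be a cutoff equal to $1$ for $y\le c/3$ and to $0$ for $y\ge c/2$.
Put
$$\tau=\chi\sqrt{\delta m}\,e^{imz},\qquad \Psi_1=\tau a+\tau^2\theta,\qquad
\Psi=\Phi_0+\Psi_1 .$$
By \eqref{eq:null}, $\Psi$ is null, and $\Phi_0,a,\theta$ are linearly independent. Hence
$|\Psi|\ge(1+|\tau|^2)/C_f$. Since $e^{imz}$ and $\Phi_0$ are holomorphic,
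$$|\db\Psi|\le C_f\sqrt m\,e^{-my}(1+|\tau|).$$
So \eqref{eq:skew} gives a smooth $\gamma$ with $\db\Psi=\gamma\Psi$ and
$|\gamma|\le C_f\sqrt m\,e^{-my}$. It follows that
\begin{equation}\label{eq:data}
\|\tau^2\theta\|\le C\delta,\qquad \|\tau a\|+\|\gamma\|=o(1).
\end{equation}

\emph{The contraction.} The right sides of \eqref{eq:system} are smooth in $u=(\xi,S)$,
and jointly real linear in $(\Psi,\Phi_0,\gamma)$. So the system can be written
$$\cL u=\cN(u),\qquad \cN(u)=\cN_0(u)+\cN_1(u)\Psi_1+\cN_2(u)\gamma ,$$
where the $\cN_i$ are pointwise functions of $u$. For $|u|\le1/C$, the functions $\cN_1$
and $\cN_2$ and their first derivatives in $u$ are bounded by $C$. Also $\cN_0(0)=0$ and
$$|\cN_0(u)-\cN_0(u')|\le C_f(|u|+|u'|)\,|u-u'| .$$
By \eqref{eq:data}, $\|\cN(0)\|\le C_1\delta$ for large $m$, with $C_1$ independent of
$f$.

Consider $v\mapsto\cN(u(v))$ on the ball $\|v\|\le2C_1\delta$ of continuous data. By
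\eqref{eq:data} and the first bound in \eqref{eq:bounds}, the terms containing $\cN_1$ and
$\cN_2$ have Lipschitz constant at most $C\delta+o(1)$. By the second bound, the term
$\cN_0$ has Lipschitz constant at most $C_f\sup\rho w=o(1)$. So there is $\delta_0$,
independent of $f$, such that for $\delta\le\delta_0$ and large $m$ the map has Lipschitz
constant at most $1/2$ and preserves the ball. Let $v$ be its fixed point and
$(\xi,S)=u(v)$. Then $\cL u\doteq\cN(u)$ and $\sup|u|\le C\delta$.

\emph{The remaining equations.} We must show that the form
$$\sigma=df_\xi-\omega=P(\xi)(\nabla\xi-W)$$
vanishes. By (a), equation \eqref{eq:phi} holds, and its imaginary part is
$d_\nabla\omega+\hat A\wedge\omega=0$. The Levi-Civita connection has no torsion, so
$d_\nabla df_\xi+A_\xi\wedge df_\xi=0$. By approximation, this holds weakly wherever
$\xi\in W^{1,3}$. Subtracting gives
\begin{equation}\label{eq:sigma}
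d_\nabla\sigma+A_\xi\wedge\sigma+\big(B(\xi)P(\xi)^{-1}\sigma\big)\wedge\omega=0 .
\end{equation}

On $X_c$, condition (c) says $\sigma=-P(\xi)*\nabla k$. There $|\omega|\le C_f$ and
$\|\xi\|_{W^{1,3}}=o(1)$, so $\|A_\xi\|_{L^3}+\sup|B(\xi)|=o(1)$. Pair \eqref{eq:sigma}
with $k$ and integrate by parts. We obtain
$$\|\nabla k\|_{L^2}^2\le o(1)\|\nabla k\|_{L^2}\|k\|_{L^6}\le o(1)\|\nabla k\|_{L^2}^2 .$$
Hence for large $m$ we have $\sigma=0$ on $X_c$, and $\xi$ is $C^1$ there.

In the collar, $\xi$ solves $\nabla_y\xi=W(\partial_y)$, with $C^1$ initial values on
$y=c$. The right side is a smooth function of $z$, $\xi$ and $S$. In a local frame,
Gronwall's inequality gives
$$|\xi(x+h,y)-\xi(x,y)|\le C_m\Big(|h|+\int_y^c|S(x+h,y')-S(x,y')|\,dy'\Big),$$
with a constant which may depend on $m$. Since $S\in W^{1,3}$, it follows that
$\xi\in W^{1,3}(Y)$. So \eqref{eq:sigma} holds in the collar and across $y=c$. There
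$\sigma=\sigma_x\,dx$, so the only component of $A_\xi$ which enters is
$A_\xi(\partial_y)$, and this is bounded. On almost every line of constant $x$, equation
\eqref{eq:sigma} is thus a linear homogeneous differential equation for $\sigma_x$, with
bounded coefficients. Since $\sigma_x=0$ for $y>c$, we have $\sigma=0$ everywhere.

Both equations \eqref{eq:system} now hold, and elliptic regularity makes $(\xi,S)$ smooth
in the interior of $Y$. By Proposition \ref{prop:gauge}, $f_\xi$ is a $T$-surface on a
neighborhood of $X$. We take $\xi_m=\xi$.

\emph{The estimates.} On a compact subset of the interior of $X$, both $w$ and $\Psi_1$
tend to zero. So $u\to0$ and $(f_\xi)_z=e^S\Psi\to\Phi_0$ there. This is the $C^1$
convergence.

The first component of $v=\cN(u)$ is $P(\xi)^{-1}2\Re(e^S\Psi_1dz)$, up to a term of norm
$o(1)$. Therefore
$$\|v_1-2\Re(\tau^2\theta\,dz)\|\le C\delta\,\sup\big(|\xi|^2+|S|\big)+o(1).$$
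This is at most $C\delta^2$ for large $m$. If $T=0$, the second component of $\cN_1$
vanishes when $\xi=0$. In that case $\|v_2\|\le C\delta^2$, so $\sup|S|\le C\delta^2$ by
Theorem \ref{thm:linear}, and the bound improves to $C\delta^3$. Now apply $\cI$ and use
Theorem \ref{thm:linear}. For large $m$ we find
$$|\xi-\delta\Im(e^{2imz}\theta)|\le C\epsilon$$
in the collar, while $\xi=o(1)$ on $X_c$. Since $\theta$ is null,
$|\Im(e^{2imz}\theta)|=b\,e^{-2my}/\sqrt2$. This gives (i). The factor $e^{-2my}$
concentrates at $y=0$, so (ii) follows from the choice of $\theta$.

Finally let $b\equiv1$. For $0\le y\le1/m$ and large $m$ we have
$|e^S\Psi|\ge\delta m/C$. So a path from $p_0$ to $\partial X$ has $f_\xi$-length at least
$\delta/C$ in this strip. For fixed small $t>0$, the part of the path before it first
meets $y=t$ has length at least $\rad f-C_ft-o(1)$. Choosing $t$ small and then $m$ large
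gives (iii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:linear}]
We first solve the equations without weights on the fixed surface $X'$. Let
$$(\xi,k,S)\in W^{1,3}(X_c)\times W^{1,3}_0(X_c)\times W^{1,3}(X').$$
Extend $\xi$ continuously over the collar of $X'$ by
$\nabla_y\xi=2\Re(S\Phi_0\,dz)(\partial_y)$, and put
$$\Lambda(\xi,k,S)=\big(\nabla\xi+*\nabla k-2\Re(S\Phi_0\,dz),\
\db S+\Theta'(\xi,S\Phi_0)\big)\in L^3(X_c)\times L^3(X').$$
We claim that $\Lambda$ has a bounded right inverse.

Since $W^{1,3}$ embeds compactly in $C^0$, the operator $\Lambda$ is a compact
perturbation of $(\nabla\xi+*\nabla k,\db S)$. The first component of this is the
Cauchy-Riemann operator on $\xi+ik$, with boundary values in the totally real subbundle
$E$. Such an operator is Fredholm \cite[Appendix C]{M-S}. The second component has a
bounded right inverse, since $X'$ lies in an open Riemann surface. So $\Lambda$ has a right
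inverse modulo operators of finite rank, and it is enough to show that its range is dense.

Let $g_1$ be smooth with support in the interior of $X_c$, and let $g_2$ be smooth on
$X'$. We begin by finding a Lipschitz 1-form $\sigma=2\Re(s\,dz)$ on $X'$ with
\begin{equation}\label{eq:compat}
\Im(\nabla_{\bar z}s+g_2\Phi_0)=0 .
\end{equation}
This equation prescribes $d_\nabla\sigma$. On $X_c$ take $\sigma=g_1-*\nabla k$, where $k$
solves the resulting Dirichlet problem for $\nabla^*\nabla$. Then $\sigma(\partial_y)=0$ on
$y=c$, because $k$ vanishes there. In the collar take $\sigma=\sigma_x\,dx$, and integrate
\eqref{eq:compat} in $y$ from the values on $y=c$. The result is continuous and piecewise
smooth. It now suffices to solve $\cL(\xi,S)=(\sigma,g_2)$ on $X'$, for then
$\Lambda(\xi,k,S)=(g_1,g_2)$.

Put $\cP(\xi,\varphi)=\db\varphi+\Theta'(\xi,\varphi)\Phi_0$. We need three facts about
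it. First,
$$\cP(0,s)=\nabla_{\bar z}s-iT(\bar\Phi_0,s)-iT(\bar s,\Phi_0)$$
has the same imaginary part as $\nabla_{\bar z}s$. Second, $\cP(\xi,\nabla_z\xi)$ is the
linearization at $f$ of $\nabla_{\bar z}F_z-iT(F_{\bar z},F_z)$, and so is real. Third, if
$F$ is an immersion with induced metric $h$, the normal part of this last expression is
$$h_{z\bar z}\big(\vec H-T(e_1,e_2)\big)
+\Re(h_{zz}\II_{\bar z\bar z})/h_{z\bar z}+O(|h_{zz}|^2).$$
So the normal part $\cP(\xi,\nabla_z\xi)^\perp$ is $|f_z|^2\cF_1'(\xi)$ plus a pointwise
linear function of $\cF_2'(\xi)$.

By the third fact and Proposition \ref{prop:onto}, there is $\xi\in W^{2,3}(X')$ with
$$\nabla_z\xi\cdot\Phi_0=s\cdot\Phi_0,\qquad
\cP(\xi,\nabla_z\xi)^\perp=\Re\big(\cP(0,s)+g_2\Phi_0\big)^\perp .$$
Put $\varphi=\nabla_z\xi-s$, so that $\varphi\cdot\Phi_0=0$. The vector
$\cP(\xi,\varphi)-g_2\Phi_0$ is real, by \eqref{eq:compat} and the first two facts. Its
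normal part is zero by the choice of $\xi$. It is also orthogonal to $\Phi_0$, since
$\db\Phi_0=0$ and $\Theta'$, $g_2$ are skew. A real vector orthogonal to $\Phi_0$ is
normal, so $\cP(\xi,\varphi)=g_2\Phi_0$.

Use \eqref{eq:skew} to choose $S_1\in W^{1,3}$ with $S_1\Phi_0=\varphi$. Then
$g_2-\db S_1-\Theta'(\xi,\varphi)$ takes values in the holomorphic subbundle of
$\mathfrak{so}(E_\C)$ which annihilates $\Phi_0$. It therefore equals $\db S_2$ for a
$W^{1,3}$ section $S_2$ of that subbundle. Now $\cL(\xi,S_1+S_2)=(\sigma,g_2)$, which
proves the claim.

It remains to treat the weights. In the upper half plane, with coordinate
$\zeta=x+i\rho$, the operator
$$Gv(\zeta)=\frac1\pi\iint
\Big(\frac1{\zeta-\zeta'}-\frac1{\zeta-\bar\zeta'}\Big)v(\zeta')\,dx'd\rho'$$
is a right inverse of $\partial/\partial\bar\zeta$ on bounded data of compact support, and
takes such data to $W^{1,3}_{\rm loc}$. If $|v|\le\rho^{-5/4}$, then
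$$|Gv(\zeta)|\le\frac2\pi\iint
\frac{(\rho')^{-1/4}\,dx'd\rho'}{|\zeta-\zeta'|\,|\zeta-\bar\zeta'|}=C\rho^{-1/4},$$
since the integral converges and is homogeneous of degree $-1/4$.

Cut each component of the collar of $Y$ into two rectangles. On each, apply $G$ to $v_2$,
extended by zero and written in a real orthonormal frame of $E$. Multiply by a fixed cutoff
which equals $1$ near that rectangle, and add the results. This gives a section $S^0$ with
$$|S^0|\le Cw\|v_2\|,\qquad |\db S^0-v_2|\le C_f\,w\|v_2\|\quad\text{on }Y.$$
The first constant is independent of $f$ because the frames are orthonormal. The second
bound accounts for the connection terms and the derivatives of the cutoffs, and for $v_2$
itself on $X_c$, where $\rho\ge c$.

Put $\xi^0=\cI\big(v_1+2\Re(S^0\Phi_0\,dz)\big)$. Since $\int w\,dy\le Cm^{-1/4}$, we have
$|\xi^0-\cI v_1|\le C_fm^{-1/4}\|v\|$. The pair $(\xi^0,S^0)$ satisfies (b). Its errors in
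the first equation on $X_c$, and in the second equation on $Y$, are at most $C_fw\|v\|$
pointwise. Their $L^3$ norms are therefore at most $C_fm^{-1/4}\|v\|$. Extend the second
error by zero to $X'$, and remove both with the right inverse of $\Lambda$. That inverse
does not depend on $m$. So the correction is at most $C_fm^{-1/4}\|v\|$, both in $C^0(Y)$
and in $W^{1,3}(X_c)$. The corrected pair is $u(v)$.
\end{proof}

\end{document}
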